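# Squarefree discriminants of binary forms via Hecke's theorem on the different

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhargava, Shankar and Wang proved that integral binary forms of degree $n$ have squarefree discriminant, and define maximal orders, with the expected densities. We give a short new proof that treats odd and even $n$ together. It also improves the power saving to $1/(n+1)$ for every $n\ge3$.

## 1. Introduction

Fix $n\ge 2$. Let $f=a_0x^n+\dots+a_ny^n$ be an integral binary form, with height $H(f)=\max|a_i|$ and discriminant $\Delta(f)$. If $f$ is irreducible over $\mathbb Q$ and $f(\theta,1)=0$, let $R_f$ be the order in $\mathbb Q(\theta)$ spanned by $1$ and the elements $a_0\theta^k+\dots+a_{k-1}\theta$ for $1\le k<n$. It has discriminant $\Delta(f)$. Put
$$\delta=\min\Big(\frac14,\frac1{n+1}\Big).$$
Implied constants depend only on $n$ and $\varepsilon$.

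**Theorem 1.** *We have*
$$\#\{f:H(f)\le X,\ \Delta(f)\text{ squarefree}\}=(2X)^{n+1}\prod_p\alpha_n(p)+O(X^{n+1-\delta+\varepsilon}),$$
$$\#\{f\text{ irreducible}:H(f)\le X,\ R_f\text{ maximal}\}=(2X)^{n+1}\prod_p\beta_n(p)+O(X^{n+1-\delta+\varepsilon}).$$
*Here $\alpha_2(2)=1/2$, $\alpha_n(2)=3/8$ for $n\ge3$, and the other factors are as follows.*

| | $\alpha_n(p)$, $p$ odd | $\beta_n(p)$ |
|---|---|---|
| $n=2$ | $(1-p^{-1})(1+p^{-1}-p^{-3})$ | $1-p^{-2}-p^{-3}+p^{-4}$ |
| $n=3$ | $(1-p^{-2})^2$ | $(1-p^{-2})(1-p^{-3})$ |
| $n\ge4$ | $(1-p^{-1})^2(1+p^{-1})(1+p^{-1}-p^{-2})$ | $(1-p^{-2})(1-p^{-3})$ |

The difficulty lies in the following tail estimate.

**Theorem 2.** *For $M\ge1$, the number of $f$ with $H(f)\le X$ such that $m^2\mid\Delta(f)$ for some squarefree $m>M$ is*
$$O\big(X^{n+1+\varepsilon}/M+X^{n+1-\delta+\varepsilon}\big).$$

### Previous work

Poonen [7] obtained densities of squarefree values of polynomials assuming the $abc$ conjecture. Bhargava, Shankar and Wang treated discriminants unconditionally, for monic polynomials in [2] and for binary forms in [3]. We use the numbering and exponents of the arXiv version of [3]. It proves Theorem 1 with $\delta$ replaced by $1/(5n)$ for odd $n$ and by $1/(88n^6)$ for even $n$.

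The part of the tail where $p^2\mid\Delta(f)$ is forced by $f\bmod p$ yields to the sieve of Ekedahl [4] and Bhargava [1]; see Patil [6] for a recent refinement. For the remaining part, the only proof I know is that of [3]. It lifts forms to distinguished orbits of pairs of symmetric matrices and constructs two invariants of these orbits. It then estimates a main body, a shallow cusp and a deep cusp, using the Selberg sieve in the main body. Even degrees need a second and much longer argument, which counts singular symmetric matrices in skew regions.

### What is new

The proof below uses none of that machinery, quotes nothing from [2] or [3], and does not depend on the parity of $n$. Theorems 1 and 2 contain Theorems 1, 2, 5(b), 5(c) and 6 of [3], with better exponents. There is one correction: the arXiv version of [3] prints a different value of $\alpha_4(p)$, and the direct count in §5 shows that $n=4$ follows the same formula as $n\ge5$.

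The idea is as follows. Typically $p^2\mid\Delta(f)$ because the scheme $f=0$ is singular at a point $(p,r)$. We count these points first, and the forms afterwards.

Hecke's theorem makes $\theta$ a self-adjoint operator on a unimodular lattice that is a module over the *maximal* order. A singular point then forces the eigenvalue $r$ to have an eigenspace of dimension at least two modulo $p$. After any rank-one perturbation $r$ is still an eigenvalue, so each point can be recovered from many different matrices. There are only about $X^{n+1}$ such operators in all, so there are few points.

Square roots of the inverse different were related to symmetric matrices by Swaminathan [8], following work of Bhargava and Wood. Trading a condition modulo $p^2$ for a codimension-two condition modulo $p$ on a larger space is an idea of Bhargava [1].

### Classical inputs

**(H)** (Hecke [5, Theorem 176].) The different of a number field is a square in the ideal class group.

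**(L)** (Minkowski.) A Euclidean lattice of fixed rank has a *reduced* basis: its lengths are increasing and comparable to the successive minima $\nu_i$, and their product is comparable to the covolume. The number of lattice vectors of length at most $X$ is $\ll\prod_i\max(1,X/\nu_i)$.

**(W)** (Wall [9, §5].) A nondegenerate symmetric pairing $G\times G\to\mathbb Q/\mathbb Z$ on a finite abelian group is an orthogonal sum of pairings on groups $\mathbb Z/\ell^k$ ($\ell$ prime) and $(\mathbb Z/2^k)^2$. The summands can be taken from a list with boundedly many members for each prime power.

We also use the divisor bound, the irreducibility of $\Delta$, and the estimate $H(gh)\asymp H(g)H(h)$. The last shows, on summing over dyadic ranges of $H(g)$, that only $O(X^{n+\varepsilon})$ forms of height at most $X$ are reducible over $\mathbb Q$.

For a positive integer $a$, let $q(a)$ be its powerful part, that is, $a$ divided by the product of the primes that divide it exactly once. There are $O(Y^{1/2})$ powerful numbers up to $Y$. Hence
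$$\#\{a\le X:q(a)>Q\}\ll XQ^{-1/2},\qquad \sum_{a\le X}q(a)\ll X^{3/2}.\tag{1}$$

## 2. Singular points

A *point* is a pair $P=(p,r)$ with $p$ prime and $r\in\mathbb P^1(\mathbb F_p)$. A form $f$ *vanishes* at $P$ if $r$ is a root of $f\bmod p$. It is *singular* at $P$ if $p^2\mid f(v)$ for every $v\in\mathbb Z^2$ whose reduction represents $r$. These notions are $\mathrm{SL}_2(\mathbb Z)$-equivariant.

For $r=(0:1)$, being singular means that $p\mid a_{n-1}$ and $p^2\mid a_n$. So the forms of degree $n$ singular at $P$ make up a lattice $\Lambda_P$ of index $p^3$ in $\mathbb Z^{n+1}$.

**Lemma 3.** *Suppose $p\mid\Delta(f)$.*

*(a) Suppose $f\bmod p$ has exactly one repeated root $r$, and it is a double root. If $p$ is odd, then $p^2\mid\Delta(f)$ if and only if $f$ is singular at $(p,r)$. If $p=2$, then $4\mid \Delta(f)$.*

*(b) In all other cases $p^2\mid\Delta(f)$.*

*Proof.* (a) The root $r$ is defined over $\mathbb F_p$; move it to $(0:1)$. By Hensel's lemma $f=(x^2+bxy+cy^2)g$ over $\mathbb Z_p$, where $p\mid b,c$ and $g\bmod p$ is separable and nonzero at $r$. Then $\Delta(f)$ is a unit times $b^2-4c$, and $f$ is singular at $(p,r)$ exactly when $p^2\mid c$.

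(b) This is clear if $p\mid f$. Otherwise, after an unramified extension of $\mathbb Z_p$ and a change of variables, $a_0$ is a unit. Modulo $p$, the polynomial $f(x,1)$ and its derivative have a common factor of degree at least two. So their Sylvester matrix, whose determinant is $\pm a_0\Delta(f)$, has corank at least two modulo $p$. ∎

A singular point of a primitive form $f$ is *isolated* if no repeated irreducible factor of $f$ over $\mathbb Z$ vanishes there. In that case the product $f_1$ of the unrepeated factors is singular at the point, so $p$ divides the nonzero integer $\Delta(f_1)$. Thus a primitive form of height at most $X$ has $O(\log 2X)$ isolated singular points.

## 3. Counting points

**Proposition 4.** *Only $O(X^{n+1-\delta+\varepsilon})$ points are isolated singular points of primitive forms of degree $n$ and height at most $X$.*

We begin with some reductions. By interpolation, $|f(1,k)|\gg H(f)$ for some $k\in\{0,\dots,n\}$. The substitution $f\mapsto f(x,y+kx)$ permutes the points, so we may assume $|a_0|\gg H(f)$. Splitting into dyadic ranges, we may assume that $|a_0|\asymp X$ and that $X$ is large.

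Each form contributes $O(\log X)$ points. We may therefore discard the reducible forms and, by (1), those with $q(|a_0|)>X^{2\delta}$. We may also discard the $O(X^{2+\varepsilon})$ points with $p\le X\log X$.

For each remaining point $P=(p,r)$, fix a primitive irreducible $f$ that is singular at $P$ and satisfies
$$H(f)\le X,\qquad |a_0|\asymp X,\qquad q(|a_0|)\le X^{2\delta}.$$
Since $p>X\log X$, we have $p\nmid a_0$. So $r\ne\infty$, and we represent $r$ by an integer.

For a rational symmetric $n\times n$ matrix $T$, put
$$W(T)=\{v\in\mathbb Z^n:Tv\in\mathbb Z^n\},\qquad \operatorname{den}T=[\mathbb Z^n:W(T)].$$
The matrix $(\operatorname{den}T)\,T$ is integral.

### 3.1. From a point to matrices

**Lemma 5.** *For each remaining point $P$ there are integral powers of two $\lambda_1\le\dots\le\lambda_n$ with*
$$\lambda_i\lambda_{n+1-i}\asymp1,\qquad\lambda_n^2\ll X,\tag{2}$$
*and $B=\prod_{i<j}\lambda_j/\lambda_i$ distinct pairs $(J,T)$ of rational symmetric matrices, such that:*

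1. *$J$ is integral, $\det J=\pm1$, $\operatorname{den}T=|a_0|$, and $J_{ij},T_{ij}\ll\lambda_i\lambda_j$;*
2. *$\det(xJ-T)=\det(J)\,f(x,1)/a_0$;*
3. *$rJ-T$ has rank at most $n-2$ modulo $p$.*

*Proof.* Let $K=\mathbb Q(\theta)$, with ring of integers $\mathcal O$ and different $\mathfrak d$. Since $|a_0|\asymp X$, all conjugates $\sigma\theta$ are $O(1)$.

By (H), there are $\kappa\in K^\times$ and a fractional ideal $\mathfrak b$ with $\kappa\mathfrak b^2=\mathfrak d^{-1}$. Then $\mathfrak b$ is self-dual for the form $\langle z,z'\rangle=\operatorname{Tr}(\kappa zz')$. For a basis $e_1,\dots,e_n$ of $\mathfrak b$, put
$$J_{ij}=\langle e_i,e_j\rangle,\qquad T_{ij}=\langle \theta e_i,e_j\rangle .$$
Then $J$ is integral with determinant $\pm1$, and $J^{-1}T$ is the matrix of multiplication by $\theta$. This gives property 2.

By self-duality, $W(T)$ corresponds to $\{z\in\mathfrak b:\theta z\in\mathfrak b\}=\mathfrak a\mathfrak b$, where $\mathfrak a$ is the denominator ideal of $\theta$. As $f$ is primitive, Gauss's lemma gives $N\mathfrak a=|a_0|$. So $\operatorname{den}T=|a_0|$.

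*Rank.* Put $\eta=\theta-r$. Since $f$ is singular at $P$, the monic minimal equation of $\eta$ can be written
$$\gamma\eta^2+c_1\eta+c_0=0,\qquad \gamma\in\mathbb Z_{(p)}[\eta],\quad c_1\in p\mathbb Z_{(p)},\quad c_0\in p^2\mathbb Z_{(p)}.$$
Then $\omega=c_0/(p\eta)$ satisfies $\omega^2+(c_1/p)\omega+\gamma c_0/p^2=0$, so $\omega\in\mathcal O\otimes\mathbb Z_{(p)}$. The adjugate of multiplication by $\eta$ is multiplication by $N(\eta)/\eta=\pm p\omega$. Because $\mathfrak b$ is an $\mathcal O$-module, this adjugate vanishes modulo $p$. This gives property 3.

*Sizes.* Give $K\otimes\mathbb R$ the norm $\|z\|^2=\sum_\sigma|\sigma\kappa|\,|\sigma z|^2$. The squared covolume of $\mathfrak b$ is $|N\kappa|\,|\det(\sigma e_j)|^2=|\det J|=1$. Take a reduced basis, and round its lengths to powers of two $\lambda_i$. Then $\prod\lambda_i\asymp1$, and Cauchy–Schwarz gives $J_{ij},T_{ij}\ll\lambda_i\lambda_j$.

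Since $\det J\ne0$, the top left $i\times(n+1-i)$ block of $J$ is nonzero. Hence $\lambda_i\lambda_{n+1-i}\gg1$ for all $i$. The product of these $n$ numbers is $\asymp1$, so each is $\asymp1$.

The order $R_f\subset\mathcal O$ has a basis whose conjugates are all $O(X)$. Multiplying $e_1$ by this basis gives $n$ independent vectors in $\mathfrak b$ of length $O(X\lambda_1)$. So $\lambda_n\ll X\lambda_1\asymp X/\lambda_n$, which proves (2).

*Multiplicity.* The $B$ bases
$$e_j+\sum_{i<j}c_{ij}e_i\qquad(c_{ij}\in\mathbb Z,\quad 0\le c_{ij}<\lambda_j/\lambda_i)$$
also have lengths $O(\lambda_j)$, so they all give pairs with properties 1–3. If two of them give the same pair, the linear map taking one to the other commutes with $\theta$ and fixes $e_1$. It is therefore the identity. ∎

There are $O(X^\varepsilon)$ possibilities for $\lambda=(\lambda_1,\dots,\lambda_n)$. For the rest of §3 we fix $\lambda$ and consider only the points with this $\lambda$.

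### 3.2. There are few matrices

**Lemma 6.** *Let $a\ll X$. The number of pairs $(J,T)$ of symmetric matrices with $J$ integral, $\operatorname{den}T=a$ and $J_{ij},T_{ij}\ll\lambda_i\lambda_j$ is*
$$\ll BX^{n+\varepsilon}\big(1+q(a)\lambda_n^2/X\big)^{n/2}.$$

*Proof.* Write $q=q(a)$. The group $G=\mathbb Z^n/W(T)$ has order $a$ and carries the nondegenerate pairing $b(v,v')=v^{\mathsf T}Tv'\bmod\mathbb Z$. By (W), if $\ell^k$ exactly divides $a$, the $\ell$-part of $(G,b)$ is a sum of at most $n$ members of a list of length $O(k)$. So there are $O(a^\varepsilon)$ possibilities for $(G,b)$ up to isomorphism.

Fix one. The class of $T$ modulo integral matrices is determined by the images $g_1,\dots,g_n\in G$ of the standard basis, since $T_{ij}\equiv b(g_i,g_j)$.

Split $G$ orthogonally into a group of order $q$ and a cyclic group of squarefree order $a'=a/q$. On the latter, $b(g,g)=cg^2/a'$ with $c$ prime to $a'$. Once the first component of $g_i$ is chosen, the bound $T_{ii}\ll\lambda_i^2$ leaves $O(a'\lambda_i^2+1)$ values for the square of the second. Each value has $O(a^\varepsilon)$ square roots modulo $a'$. So there are $O(X^\varepsilon(X\lambda_i^2+q))$ choices for $(g_i,T_{ii})$ when $\lambda_i\le1$. When $\lambda_i>1$ the same bound is trivial, as there are $a$ choices for $g_i$ and then $O(\lambda_i^2)$ for $T_{ii}$.

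The entries $T_{ij}$ with $i<j$ and $J_{ij}$ with $i\le j$ now have $O(\max(1,\lambda_i\lambda_j))$ choices each. By (2), these contribute
$$\prod_{1\le i,j\le n}\max(1,\lambda_i\lambda_j)\asymp\prod_{1\le i,j\le n}\max(1,\lambda_j/\lambda_i)=B.$$
Finally,
$$\prod_i(X\lambda_i^2+q)\asymp X^n\prod_i\Big(1+\frac q{X\lambda_i^2}\Big).$$
The factors with $i>n/2$ are bounded, since then $\lambda_i\gg1$. In the others, $\lambda_i^{-2}\ll\lambda_n^2$. ∎

### 3.3. Rank-one perturbations remember the point

Let $(J,T)$ be one of the pairs attached to $P$ by Lemma 5. A *perturbation of $T$ in direction $u$* is a matrix $T'=T+\tau uu^{\mathsf T}$, where $\tau\in\mathbb Q$ and $u\in\mathbb Z^n$ is primitive of size $X^{O(1)}$, such that
$$\operatorname{den}T'\ll X,\qquad T'_{ij}\ll\lambda_i\lambda_j .$$

**Lemma 7.** *The triple $(J,T',\pm u)$ determines $P$ up to $O(1)$ possibilities. Together with $P$, it determines $T$.*

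*Proof.* For $s\in\mathbb Q$ we have
$$\det(xJ-T-suu^{\mathsf T})=\det(xJ-T)-sD(x),\qquad D(x)=u^{\mathsf T}\operatorname{adj}(xJ-T)\,u.$$
Let $z\in K^\times$ be the element with coordinate vector $J^{-1}u$. Then
$$\frac{D(x)}{\det(xJ-T)}=\sum_\sigma\frac{\sigma(\kappa z^2)}{x-\sigma\theta}.$$
All $n$ residues are nonzero, so $D(x)$ is coprime to $\det(xJ-T)$. Hence distinct matrices $S$ on the line $T'+\mathbb Q\,uu^{\mathsf T}$ give coprime polynomials $\det(xJ-S)$. In particular, $T$ is the only matrix on this line with property 2, which proves the second claim.

Now put $F_0=\det(xJ-T')$ and $F_1=\det(xJ-T'-uu^{\mathsf T})$. Since $p>X\log X$, the matrices $T'$ and $T'+uu^{\mathsf T}$ are $p$-integral. Each differs from $T$ by a matrix of rank at most one, so property 3 gives $F_0(r)\equiv F_1(r)\equiv0\pmod p$.

Thus $p$ divides the numerator of $\operatorname{Res}(F_0,F_1)$, which is a nonzero integer of size $X^{O(1)}$. This leaves $O(1)$ choices for $p$. Then $r$ is one of at most $n$ roots of $F_0$ modulo $p$. ∎

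If $\lambda_n$ is large, we get many perturbations by adding integers to $T_{nn}$. The next lemma supplies perturbations for any $\lambda$.

**Lemma 8.** *$T$ has $\gg X^{2/n}/\log X$ perturbations $T'$ whose direction $\pm u$ can be recovered from $T'$ and $\lambda$ alone.*

*Proof.* For the norm $|v|^2=\sum\lambda_i^2v_i^2$, the lattice $W(T)$ has covolume $\asymp X$. Take a reduced basis $b_1,\dots,b_n$, so that $|b_n|\gg X^{1/n}$. Define $w\in\mathbb Q^n$, using the ordinary dot product, by
$$w\cdot b_i=0\quad(i<n),\qquad w\cdot b_n=1.$$
The distance from $b_n$ to the span of the other $b_i$ is $\gg|b_n|$. So there is a constant $c\ge1$ with
$$|w\cdot v|\le c\,|v|/|b_n|\qquad(v\in\mathbb R^n).\tag{3}$$
In particular $w_i\ll\lambda_iX^{-1/n}$.

The dual lattice of $W(T)$ is $\mathbb Z^n+T\mathbb Z^n$, so $w=Tz+y$ for some $y,z\in\mathbb Z^n$. Then $a_0w$ is integral, and a primitive vector $u$ proportional to $w$ has size $X^{O(1)}$.

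For each prime $t\le X^{2/n}$, choose an integer $s$ not divisible by $t$ such that
$$d:=s+t\,(w\cdot z)\in(c,c+2].$$
Put
$$T'=T-\frac td\,ww^{\mathsf T},\qquad b'=sb_n+tz.$$
Then $T'_{ij}\ll\lambda_i\lambda_j$ and $w\cdot b'=d$. Different primes $t$ give different $T'$, because $d/t=s/t+w\cdot z$ and $s/t$ is in lowest terms.

We claim that $b_1,\dots,b_{n-1},b'$ is a basis of $W(T')$. These vectors lie in $W(T')$, since $T'b_i=Tb_i$ for $i<n$ and $T'b'=sTb_n-ty$. Conversely, let $v\in W(T')$ and put $k=(t/d)\,w\cdot v$, so that $T'v=Tv-kw$.

- Taking the dot product with $b_n$ gives $k=(Tb_n)\cdot v-b_n\cdot T'v\in\mathbb Z$.
- Next, $T(v-kz)=T'v+ky$ is integral, so $v-kz\in W(T)$.
- Hence $w\cdot(v-kz)=ks/t$ is an integer, so $t\mid k$.

Now $v-(k/t)b'$ lies in $W(T')\cap w^\perp=W(T)\cap w^\perp$, which has basis $b_1,\dots,b_{n-1}$. This proves the claim.

It follows that $\operatorname{den}T'=d\operatorname{den}T\ll X$, so $T'$ is a perturbation. Every $v\in W(T')$ outside $w^\perp$ has $|w\cdot v|\ge d>c$, and so $|v|>|b_n|$ by (3). Therefore $w^\perp$ is the span of the vectors of $W(T')$ whose length is at most its $(n-1)$-st successive minimum. This recovers $\pm u$. ∎

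### 3.4. Proof of Proposition 4

Let $N$ be the number of remaining points with the given $\lambda$. Suppose that for every pair $(J,T)$ we have $L$ perturbations whose directions can be recovered from $T'$ and $\lambda$. By Lemma 7, each point then gives $BL$ distinct pairs $(J,T')$, and each such pair comes from $O(1)$ points. Lemma 6 gives
$$N\ll\frac{X^{n+\varepsilon}}{L}\sum_a\big(1+q(a)\lambda_n^2/X\big)^{n/2},\tag{4}$$
where $a\ll X$ runs over the values of $\operatorname{den}T'$ that occur.

*Case 1: $\lambda_n^2\ge X^\delta$.* Take $u=(0,\dots,0,1)$ and $\tau=1,\dots,\lambda_n^2$. These perturbations do not change the denominator, so $q(a)\le X^{2\delta}$ in (4). Since $\lambda_n^2/X\ll1$ and $(n+1)\delta\le1$,
$$N\ll\frac{X^{n+1+\varepsilon}}{\lambda_n^2}\Big(1+X^{n\delta}\,\frac{\lambda_n^2}{X}\Big)\ll X^{n+1-\delta+\varepsilon}.$$

*Case 2: $\lambda_n^2<X^\delta$.* Use Lemma 8. Since $q(a)/X\ll1$ and $n\delta<1$, (1) shows that the sum in (4) is
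$$\ll X+X^{n\delta/2}\sum_{a\ll X}\frac{q(a)}{X}\ll X.$$
Hence $N\ll X^{n+1-2/n+\varepsilon}$.

Summing over $\lambda$ completes the proof. ∎

## 4. Counting forms

**Proposition 9.** *Only $O(X^{n+1-\delta+\varepsilon})$ forms $f$ with $H(f)\le X$ have $p^2\mid\Delta(f)$ for some prime $p>X^{1/2}$.*

*Proof.* We may assume that $f$ is irreducible and $X$ is large. Either $f$ is in case (b) of Lemma 3, or it is singular at some point $(p,r)$.

**Forms in case (b).** This is Ekedahl's argument. Case (b) depends only on $f\bmod p$, so $p^2\mid\Delta(f+py^n)$ as well, and hence $p\mid(\partial\Delta/\partial a_n)(f)$. As $\Delta$ is irreducible, the ideal $(\Delta,\partial\Delta/\partial a_n)$ contains a nonzero polynomial $R\in\mathbb Z[a_0,\dots,a_{n-1}]$.

Discard the $O(X^n)$ forms with $R=0$, and the $O(X^{n+1/2})$ forms for which $a_0$ and $a_1$ share a prime factor greater than $X^{1/2}$. For the rest, $a_0,\dots,a_{n-1}$ leave $O(1)$ choices for $p$, since $p\mid R$. The repeated roots of $f\bmod p$ are finite, so $-a_n\bmod p$ is one of at most $n-1$ critical values of $f(x,1)-a_n$. This leaves $O(X^{1/2})$ choices for $a_n$. The total is $O(X^{n+1/2})$.

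**Singular forms.** Let $N_P$ be the number of irreducible $f\in\Lambda_P$ with $H(f)\le X$. We must bound $\sum N_P$ over the points with $p>X^{1/2}$ and $N_P>0$. There are $p+1$ points for each $p$.

Let $\nu_0\le\dots\le\nu_n$ be the successive minima of $\Lambda_P$ with respect to $H$. Then $\nu_0\le X$, and by (L),
$$N_P\ll\prod_i\max(1,X/\nu_i).\tag{5}$$
If $\nu_n\le X$, this gives $N_P\ll X^{n+1}/p^3$, and these points contribute $O(X^{n+1/2})$. So assume $\nu_n>X$, in which case
$$N_P\ll(X/\nu_0)^n.\tag{6}$$
If $\nu_0\ge p^{2/n}$, then $p\le X^{n/2}$ and $N_P\ll X^n/p^2$. These points contribute $O(X^n\log X)$.

So assume also that $\nu_0<p^{2/n}$, and choose $g\in\Lambda_P$ of height $\nu_0$. The content of $g$ is less than $p$, so by minimality $g$ is primitive. Two cases remain.

*(i) $P$ is an isolated singular point of $g$.* By Proposition 4, there are $O(Y^{n+1-\delta+\varepsilon})$ such points with $\nu_0\asymp Y$. By (6), they contribute $O(X^nY^{1-\delta+\varepsilon})$. Summing over dyadic $Y\le X$ gives $O(X^{n+1-\delta+\varepsilon})$.

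*(ii) $h^2\mid g$ for a primitive irreducible form $h$ vanishing at $P$.* Put $e=\deg h\le n/2$. We have $H(h)^2\ll\nu_0<p^{2/n}$.

Every $F\in\Lambda_P$ satisfies $p^2\mid\operatorname{Res}(h,F)$. To see this, move $r$ to $(0:1)$. The last column of the Sylvester matrix is then divisible by $p$. After dividing that column by $p$, the last two columns both vanish modulo $p$ outside the last row belonging to $h$.

Consequently, if $F\in\Lambda_P$ and $h\nmid F$, then $p^2\ll H(h)^nH(F)^e$. That is,
$$H(F)\gg Z:=\big(p^2/H(h)^n\big)^{1/e}.$$
The multiples of $h$ span a space of dimension $n+1-e$, so the last $e$ successive minima are $\gg Z$. Also $X\gg Z$, because $N_P>0$. Thus (5) gives
$$N_P\ll\Big(\frac X{H(h)^2}\Big)^{n+1-e}\Big(\frac XZ\Big)^e=\frac{X^{n+1}}{p^2H(h)^{n+2-2e}}\le\frac{X^{n+1}}{p^2H(h)^2}.$$
Each $h$ has at most $n/2$ roots modulo $p$, and $O(k^{n/2})$ forms $h$ have height exactly $k$. So these points contribute
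$$\ll\sum_{p>X^{1/2}}\frac{X^{n+1}}{p^2}\sum_{k\ll p^{1/n}}k^{n/2-2}\ll X^{n+1}\sum_{p>X^{1/2}}p^{-3/2}\ll X^{n+1-1/4}.\qquad∎$$

## 5. Local densities

**The condition $p^2\nmid\Delta(f)$.** Let $s_k$ be the number of monic squarefree polynomials of degree $k$ over $\mathbb F_p$. Thus $s_0=1$, $s_1=p$, and $s_k=p^k-p^{k-1}$ for $k\ge2$.

Modulo $p$ there are $(p-1)(s_n+s_{n-1})$ forms with nonzero discriminant. There are $(p-1)(p+1)s_{n-2}$ forms as in Lemma 3(a), and a proportion $1/p$ of their lifts are singular. For odd $p$, Lemma 3 therefore gives the density
$$\frac{p-1}{p^{n+1}}\Big(s_n+s_{n-1}+(p+1)\big(1-\tfrac1p\big)s_{n-2}\Big).$$
For $p=2$ the last term is omitted. These are the values $\alpha_n(p)$ of Theorem 1.

**The condition that $R_f$ is maximal at $p$.** If $p\mid f$, then $R_f=\mathbb Z+pR_{f/p}$ is not maximal at $p$. Otherwise $\operatorname{Spec}(R_f\otimes\mathbb Z_{(p)})$ is the subscheme $f=0$ of $\mathbb P^1_{\mathbb Z_{(p)}}$, by Wood [10]. So $R_f$ is maximal at $p$ exactly when $f\notin\mathfrak m_Q^2$ for every closed point $Q$ of $\mathbb P^1_{\mathbb F_p}$, where $\mathfrak m_Q$ is the maximal ideal of $\mathbb P^1_{\mathbb Z}$ at $Q$. This is a condition on $f\bmod p^2$.

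Take a set of closed points of total degree $d$, cut out modulo $p$ by an integral form $E$ of degree $d$. Then $f$ lies in $\mathfrak m_Q^2$ for all these points exactly when $f=E^2g+pg'$ with $E\mid g'$ modulo $p$. The forms with this property and $p\nmid f$ have density $(p^{-2d}-p^{-n-1})p^{-d}$ if $2d\le n$, and there are none otherwise.

Counted with sign, such sets have generating function $\sum\mu_dt^d=(1-t)(1-pt)$, the reciprocal of the zeta function of $\mathbb P^1_{\mathbb F_p}$. By inclusion–exclusion, the required density is
$$\sum_{d\le n/2}\mu_d\,(p^{-3d}-p^{-n-1-d}).$$
For $n=2$ this is $1-p^{-2}-p^{-3}+p^{-4}$. For $n\ge3$ we may sum over $d=0,1,2$, since the term $d=2$ vanishes when $n=3$. The result is $(1-p^{-3})(1-p^{-2})$. These are the values $\beta_n(p)$.

## 6. Proofs of the theorems

Consider either condition of §5. For squarefree $m$, let $\rho(m)$ be the density of forms that fail it at every prime dividing $m$. Both $\alpha_n(p)$ and $\beta_n(p)$ are $1-O(p^{-2})$, so $\rho(m)\ll m^{-2+\varepsilon}$. For $m\le X^{1/2}$, counting in residue classes modulo $m^2$ shows that the number of these forms with $H(f)\le X$ is
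$$(2X)^{n+1}\rho(m)\big(1+O(m^2/X)\big).\tag{7}$$

*Proof of Theorem 2.* As $\delta\le1/4$, we may assume $M\le X^{1/4}$. Proposition 9 handles the forms for which $m$ has a prime factor greater than $X^{1/2}$.

Otherwise $m$ has a divisor $m'$ with $M<m'\le X^{1/2}$. Indeed, take a prime factor greater than $M$ if there is one; if there is none, multiply prime factors until the product first exceeds $M$. Summing (7) over these $m'$ gives $O(X^{n+1+\varepsilon}/M)$. ∎

*Proof of Theorem 1.* The reducible forms are absorbed by the error term. The number of irreducible forms of height at most $X$ that satisfy the chosen condition at every prime is
$$\sum_m\mu(m)\,\#\{f\text{ irreducible}:H(f)\le X,\ f\text{ fails at every }p\mid m\}.$$
For either condition, failure at every $p\mid m$ implies $m^2\mid\Delta(f)\neq0$. So each $f$ occurs in $O(X^\varepsilon)$ terms, and by Theorem 2 the terms with $m>X^{1/4}$ total $O(X^{n+1-\delta+\varepsilon})$.

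For $m\le X^{1/4}$, formula (7) and the bound on reducible forms show that the count is $(2X)^{n+1}\rho(m)+O(X^{n+\varepsilon})$. These terms therefore total
$$(2X)^{n+1}\prod_p\big(1-\rho(p)\big)+O(X^{n+1-1/4+\varepsilon}).$$
By §5, this is the stated main term. ∎
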